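\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{convention}{Conventions}
\newtheorem*{MSC}{Mathematics subject classification (2020)}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

\title[Breathers and chaos in the Ricci flow with boundary.]{Breathers and chaos in the Ricci flow with boundary.}
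\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ricci flow on compact manifolds with boundary when the conformal class and the mean curvature of the boundary are independent of time. We prove that in dimension three this flow is dynamically universal: up to an arbitrarily small $C^1$ error, every vector field on every closed manifold occurs as the Ricci flow on a family of pairwise non-isometric metrics on $[0,1]\times T^2$.

In every dimension at least three we find steady breathers which are not solitons. Hence this boundary value problem has no analogue of Perelman's monotone functionals. Finally, we show that the no local collapsing theorem fails for it as well.

\begin{MSC}
Primary: 53E20; Secondary: 35K51, 37L10, 37D10
\end{MSC}
\end{abstract}
\maketitle

\section{Introduction.}

Much of what is known about the global behaviour of the Ricci flow
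$$\frac{\partial}{\partial t}g(t)=-2\Ric(g(t))$$
on a closed manifold rests on the monotone functionals found by Perelman in \cite{Per}. The following theorem collects two of their first consequences.

\begin{theorem}\label{perelman}
Let $g(t)$, $t\in[0,T)$, $T<\infty$, be a Ricci flow on a closed manifold $M^{n+1}$.
\begin{enumerate}
\item If $g(t_1)$ and $g(t_2)$ are isometric for some $t_1<t_2$, then $g(t)$ is Ricci flat.
\item There is a $\kappa>0$ such that $\vol B_{g(t)}(x,r)\geq\kappa r^{n+1}$ whenever $r\leq1$ and $|\Rm(g(t))|\leq r^{-2}$ on this ball.
\end{enumerate}
\end{theorem}

The first statement reflects the gradient-like nature of the flow, which is the reason to expect that it leads to canonical metrics. The second makes it possible to take limits at singularities.

When $M$ has boundary, Anderson showed in \cite{And} that the conformal class $[g^T]$ of the induced metric and the mean curvature $\cH(g)$ are elliptic boundary data for the Einstein equation. Gianniotis proved in \cite{G1} that the Ricci flow can be started from any metric with these data prescribed. In \cite{G2} he proved derivative estimates up to the boundary and a compactness theorem, with a view to the analysis of singularities. Describing these flows for large times has remained an open problem, even in dimension three; see the introductions of \cite{G2} and \cite{Pul}. We consider the autonomous case
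\begin{equation}\label{data}
[g^T(t)]=[\gamma],\qquad \cH(g(t))=\eta,
\end{equation}
in which the smooth metric $\gamma$ and the smooth function $\eta$ on $\partial M$ do not depend on $t$.

In dimensions three and higher, global results are known for special boundaries or in the presence of symmetry. Shen \cite{Shen} and Chow \cite{Chow} treat flows with totally geodesic boundary, and Li \cite{Li} treats rotationally symmetric balls. There have also been several efforts to carry Perelman's functionals over. Cortissoz and Murcia \cite{CM} obtain monotonicity formulas on surfaces, and Lott \cite{Lott} computes the boundary terms in general. Pulemotov \cite{Pul} proves that the $\mathcal F$-functional is monotone under (\ref{data}) for metrics of cohomogeneity one with $\eta=0$. Jouttij\"arvi \cite{Jou} modifies the condition on $\cH$ so that the first variation of the $\lambda$-functional has no boundary term.

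In this paper we show that the flow (\ref{data}) is not gradient-like, and that its long-time behaviour is as complicated as that of a general dynamical system. The main result is the following.

\begin{theorem}\label{main}
Let $V$ be a $C^1$ vector field on a closed manifold $N$ of any dimension, and let $\varepsilon>0$. There exist boundary data $([\gamma],\eta)$ on $M=[0,1]\times T^2$, a $C^1$ family $\{g_x\}_{x\in N}$ of smooth metrics on $M$ with these data, a constant $c>0$ and a vector field $V'$ on $N$ with $\|V'-V\|_{C^1}<\varepsilon$, such that
\begin{enumerate}
\item $g_x$ and $g_{x'}$ are not isometric if $x\neq x'$.
\item For every integral curve $x(t)$ of $V'$ there are diffeomorphisms $\psi_t$ of $M$, fixing $\partial M$ pointwise and with $\psi_0=\mathrm{id}$, such that
$$g(t)=\psi_t^*g_{x(ct)},\qquad t\in\R,$$
is a smooth Ricci flow satisfying (\ref{data}).
\end{enumerate}
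\end{theorem}

In particular, every structurally stable flow occurs, up to orbit equivalence. These Ricci flows have uniformly bounded geometry for all time. Thus bounds like those in \cite{G2} give subsequential limits as $t\to\infty$, but the limits need be neither unique nor solitons.

\begin{corollary}\label{chaos}
There is a single choice of $([\gamma],\eta)$ on $[0,1]\times T^2$ for which the Ricci flow, acting on isometry classes, has a compact invariant set with positive topological entropy, infinitely many periodic orbits and a dense orbit.
\end{corollary}

Periodic orbits exist in all higher dimensions too, and with homogeneous boundary data.

\begin{theorem}\label{breathers}
For every $n\geq2$ there is a steady breather on a compact manifold $M^{n+1}$ which satisfies (\ref{data}) and is not a soliton. If $n\geq3$ one may take $M=[0,1]\times S^{n-1}\times S^1$, with $\gamma$ a product of round metrics and $\eta$ constant on each component of $\partial M$.

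Consequently, no isometry invariant functional of the metrics with these boundary data can be monotone along the Ricci flow and constant only along solitons.
\end{theorem}

On noncompact manifolds, expanding breathers were constructed by Topping \cite{Top}, by a different mechanism. Our last result, which is much more elementary, concerns the second part of Theorem \ref{perelman}.

\begin{theorem}\label{collapse}
For every $n\geq2$ there is a Ricci flow $g(t)$, $t\in[0,T)$, $T<\infty$, on $[0,1]\times T^n$ which satisfies (\ref{data}) with $\gamma$ flat and $\eta=-n$, and a constant $C$, such that
$$\frac{C^{-1}}{T-t}\leq\max_M|\Rm(g(t))|\leq\frac{C}{T-t},\qquad \vol B_{g(t)}(x,r)\leq C(T-t)r^n$$
for all $x,t,r$. In particular, this Type I singularity is collapsed at the scale $r=\sqrt{(T-t)/C}$.
\end{theorem}

All our examples have a boundary component of negative mean curvature. We do not know whether breathers with mean convex boundary exist. We also make no claim that the families in Theorem \ref{main} are attracting.

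The strategy is the following. Under (\ref{data}) the Ricci flow is the gradient flow of the Einstein--Hilbert action with respect to an \emph{indefinite} metric, the DeWitt metric. This is familiar in Euclidean quantum gravity \cite{HW}, where it has been observed that the linearized operator may have non-real eigenvalues \cite{MS,LSW}. We prove that gradient fields of cubic polynomials for indefinite metrics already contain arbitrary dynamics. We then find flat cylindrical shells for which the kernel of the linearized flow has as many positive and negative directions as we wish. By perturbing $\eta$ we add an arbitrary cubic polynomial to the action reduced to this kernel, in all variables but one.

The scheme of realizing vector fields on centre manifolds, and of reducing general fields to quadratic ones by singular perturbation, comes from the theory of reaction--diffusion equations; see Pol\'a\v cik \cite{Pol} and Vakulenko \cite{Vak}. A statement of the same form as Theorem \ref{main}, for the Euler equation in high dimensions, is due to Torres de Lizaur \cite{TdL}. In our case the equation and the manifold are fixed, and only the boundary data can be chosen.

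Section \ref{reduction} contains the reduction to finite dimensions and the result on cubic polynomials. In Section \ref{shells} we compute the spectrum of thin shells and prove Theorem \ref{breathers} for $n\geq3$. Theorem \ref{main} is proved in Section \ref{three}, and Theorem \ref{collapse} in Section \ref{collapsing}.

\section{Preliminary definitions.}

Let $M$ be a compact connected manifold of dimension $n+1\geq3$ with non-empty boundary. We write $\nu$ for the outward unit normal, $\cA=\frac12(\cL_\nu g)^T$ for the second fundamental form and $\cH$ for its trace.

\begin{definition}
A Ricci flow $g(t)$, $t\in\R$, is a steady breather if there is a $T>0$ such that $g(t+T)$ is isometric to $g(t)$ for all $t$. It is a soliton if $g(t)=\sigma(t)\psi_t^*g(0)$ for smooth families of positive numbers $\sigma(t)$ and diffeomorphisms $\psi_t$ of $M$.
\end{definition}

Fix a flat metric $\bar g$ on $M$ and $\alpha\in(0,1)$. Let $\cX$ be the space of symmetric $2$-tensors $h$ of class $C^{2,\alpha}$ such that $h^T=\varphi_h\,\bar g^T$ on $\partial M$ for some function $\varphi_h$. For $g=\bar g+h$ set $W^k=g^{ij}(\Gamma_{ij}^k-\bar\Gamma_{ij}^k)$. The Ricci--DeTurck problem is
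\begin{equation}\label{rdt}
\begin{aligned}
\partial_th=Q(h)&:=-2\Ric(g)+\cL_Wg&&\text{in }M,\qquad h(t)\in\cX,\\
0=\cB(h)&:=(W,\ \cH(g)-\eta)&&\text{on }\partial M.
\end{aligned}
\end{equation}
The flow $\psi_t$ of $-W$ fixes $\partial M$ pointwise, and $\psi_t^*g(t)$ is a Ricci flow satisfying (\ref{data}) with $\gamma=\bar g^T$. The derivatives of $Q$ and $\cB$ at $0$ are
$$Lh=\Delta h=-2\Ric'(h)+\cL_{\beta h}\bar g,\qquad Bh=(\beta h,\cH'(h)),$$
where $\beta=\dive-\frac12d\tr$. Note that $\beta L=\Delta\beta$. The kernel and the spectrum of $L$ always refer to the conditions $h\in\cX$, $Bh=0$.

These conditions satisfy the parabolic complementing condition \cite[Section 3]{G1}, and we use its standard consequences \cite{Sol}. The linear initial-boundary value problem is uniquely solvable, with Schauder and $L^p$ estimates. The operator $L$ has compact resolvent and generates an analytic semigroup on $L^p$. The map $(L,B):\cX\to C^\alpha\times C^{1,\alpha}$ is Fredholm of index zero. Solutions of (\ref{rdt}) of class $C^{2+\alpha,1+\alpha/2}$ on an open time interval are smooth.

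\begin{convention}
We work with tensors invariant under a compact group of isometries of $\bar g$, which is specified in each example. All the statements of this section and the next hold in the invariant class. Eigenvalues are counted with algebraic multiplicity.
\end{convention}

\begin{definition}
The DeWitt metric is $G_g(h,\tilde h)=\int_M\big(\langle h,\tilde h\rangle-\frac12\tr h\tr\tilde h\big)\,dV_g$. We write $G=G_{\bar g}$.
\end{definition}

Let $S(g)=\int_MR\,dV+\frac2n\int_{\partial M}\cH\,dA$. The identity
$$2\cH'(h)=(d\tr h-\dive h)(\nu)-\dive^T(h(\nu)^T)-\langle\cA,h\rangle$$
shows that, whenever $h^T$ is a multiple of $g^T$,
\begin{equation}\label{firstvar}
S'_g(h)=-G_g(\Ric(g),h)-\frac{2(n-1)}n\int_{\partial M}\cH'_g(h)\,dA_g.
\end{equation}

\begin{lemma}\label{green}
If $h,\tilde h\in\cX$ and $\beta h=\beta\tilde h=0$ in $M$, then
\begin{equation}\label{greenf}
G(Lh,\tilde h)-G(h,L\tilde h)=2(n-1)\int_{\partial M}\big(\cH'(\tilde h)\varphi_h-\cH'(h)\varphi_{\tilde h}\big)\,dA.
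\end{equation}
Every $h\in\ker L$ satisfies $\beta h=0$ and $\Ric'(h)=0$. If $G$ is nondegenerate on $\ker L$, the eigenvalue $0$ is semisimple.
\end{lemma}

\begin{proof}
By (\ref{firstvar}), formula (\ref{greenf}) is the symmetry of the second derivative of $S$ on $\bar g+\cX$ at $\bar g$. If $\beta Lh=0$ in $M$ and $\beta h=0$ on $\partial M$, then $\beta h$ is harmonic and so vanishes. This gives the second claim. Finally, suppose $Bh=0$ and $Lh\in\ker L$. Then $\beta h=0$, and (\ref{greenf}) shows that $Lh$ is $G$-orthogonal to $\ker L$. Hence $Lh=0$.
\end{proof}

If $X$ is a vector field with $X=u\nu+Y$ on $\partial M$, $Y$ tangential, then $\beta\cL_X\bar g=\Delta X$ and
\begin{gather}
(\cL_X\bar g)^T=\cL_Y\bar g^T+2u\cA,\qquad \cH'(\cL_X\bar g)=-\Delta^Tu-|\cA|^2u+Y\cH,\label{gauge}\\
G(\cL_X\bar g,\cL_X\bar g)=2\int_M|\nabla X|^2-2\int_{\partial M}\big(2u\dive^TY+\cA(Y,Y)+\cH u^2\big).\label{Ggauge}
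\end{gather}
The last formula follows by integrating $\nabla_iX_j\nabla_jX_i-(\dive X)^2=\dive(\nabla_XX-(\dive X)X)$.

\section{Reduction to finite dimensions.}\label{reduction}

\subsection{The centre manifold.}
We allow $\bar g$ and $\eta$ to depend smoothly on a finite dimensional parameter $\mu$, with $\eta=\cH(\bar g)$ at $\mu=0$. The spaces $\cX$ are identified by means of bundle isometries, and $L$, $B$ refer to $\mu=0$. Let $E$ be the real spectral subspace of the eigenvalues of $L$ on the imaginary axis, and $\Pi$ the spectral projection onto it. Centre manifolds for nonlinear boundary conditions are constructed in \cite{LPS}. We need several derivatives and parameters, so we include a proof.

\begin{lemma}\label{centre}
For every $r$ there are $C^r$ maps $h_c(y,\mu)\in\cX$ and $F(y,\mu)\in E$, defined for small $y\in E$ and $\mu$, such that $h_c(0,0)=0$, $D_yh_c(0,0)$ is the inclusion of $E$, and
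\begin{equation}\label{invariance}
D_yh_c\cdot F=Q(h_c,\mu),\qquad\cB(h_c,\mu)=0.
\end{equation}
If $h=0$ solves (\ref{rdt}) for all $\mu$, then $h_c(0,\mu)=0$ and $F(0,\mu)=0$.
\end{lemma}

Thus $h_c$ maps integral curves of $F$ to solutions of (\ref{rdt}).

\begin{proof}
Let $\|\cdot\|_\theta$ be the supremum over $j\in\Z$ of $e^{-\theta|j|}$ times a parabolic H\"older norm on the time interval $[j,j+1]$. The order of this norm is $2+\alpha$ for $w$ and $h$, $\alpha$ for $e$ and $f$, and $1+\alpha$ for $b$ below.

We claim that there is a $\theta_1>0$ such that, for $0\leq\theta\leq\theta_1$ and $\|(f,b)\|_\theta<\infty$, the problem
$$\partial_tw-Lw+e=f,\quad Bw=b,\quad w(t)\in\cX\cap\ker\Pi,\quad e(t)\in E,\qquad t\in\R,$$
has a unique solution $(w,e)=\mathcal T(f,b)$ of finite norm, and that $\mathcal T$ is bounded. Suppose first that $(f,b)$ is supported in $0<t<2$. Let $w_1$ solve $\partial_tw_1-Lw_1=f$, $Bw_1=b$, with $w_1=0$ for $t\leq0$. If $\Pi_+$ is the projection onto the finite dimensional unstable subspace, then
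$$w=(1-\Pi)w_1-e^{(t-2)L}\Pi_+w_1(2),\qquad e=(\partial_t-L)\Pi w_1$$
is a solution. It decays like $e^{-2\theta_1|t|}$ if $\theta_1$ is small compared with the spectral gap. General data are handled by a partition of unity in time. If $f=0$ and $b=0$, applying $\Pi$ gives $e=0$, and the exponential dichotomy on $\ker\Pi$ gives $w=0$. This proves the claim.

Let $\chi(y)=\epsilon\chi_1(y/\epsilon)$, where $\chi_1:E\to E$ is smooth, compactly supported and equal to the identity near $0$. Fix $y_0\in E$ and $|\mu|\leq\epsilon^2$. Given $(w,e)$ in the convex set $\mathcal K=\{\|(w,e)\|_0\leq\epsilon\}$, solve $\dot y=Ly+e$ with $y(0)=y_0$, put $h=\chi(y)+w$, and define
$$\Phi(w,e)=\mathcal T\big(Q(h,\mu)-Lh,\ Bh-\cB(h,\mu)\big).$$
We have $\|h\|_0\leq C\epsilon$, so $\|\Phi\|_0\leq C\epsilon^2$. Since $e^{tL}$ grows polynomially on $E$, the map $\Phi$ has Lipschitz constant $C_\theta\epsilon$ in the norm $\|\cdot\|_\theta$, for $\theta>0$. Set $\theta_0=\theta_1/(r+2)$. For small $\epsilon$, $\Phi$ is a contraction of $\mathcal K$ for all $\theta\in[\theta_0,\theta_1]$, and $\mathcal K$ is complete in these norms. Using the fixed point, define
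$$h_c(y_0,\mu)=y_0+w(0),\qquad F(y_0,\mu)=Ly_0+e(0).$$
While $\chi(y)=y$, the tensor $h$ solves (\ref{rdt}). By uniqueness, time translates of fixed points are fixed points. This gives (\ref{invariance}).

Regularity follows by the usual argument on a scale of spaces \cite{VvG}. Uniformly on $\mathcal K$, the $j$-th derivative of $\Phi$ maps $j$ arguments with given weights boundedly into the space whose weight is their sum. Differentiating the fixed point equation formally $j$ times in $(y_0,\mu)$ therefore gives a linear equation in the weight $j\theta_0$, whose linear part is again the contraction $D\Phi$. By induction on $j\leq r+1$, the difference quotients converge to its solution in the weight $(j+1)\theta_0$. Evaluating at $t=0$ shows that $h_c$ and $F$ are $C^r$. The fixed point is zero when $y_0=0$ and $h=0$ is a solution. Its derivative in $y_0$ vanishes at $(y_0,\mu)=(0,0)$, because the nonlinear terms are quadratic there.
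\end{proof}

\subsection{Gradient fields of indefinite metrics.}
Fix $N$, $V$ and $\varepsilon$ as in Theorem \ref{main}, and set
$$\cU=\{cV':\ c>0,\ \|V'-V\|_{C^1}<\varepsilon\}.$$

\begin{definition}
A $C^1$ vector field $F$ carries $\cU$ if there are a $C^1$ embedding $\iota$ of $N$ onto a normally hyperbolic invariant manifold of $F$, and a smooth map $\pi$ from a neighbourhood of $\iota(N)$ to $N$, such that $\pi\circ\iota=\mathrm{id}$ and $d\pi\circ F\circ\iota\in\cU$.
\end{definition}

This property is unchanged if $F$ is multiplied by a positive constant. It is also open in the $C^1_{loc}$ topology. Indeed, a compact normally hyperbolic invariant manifold persists under $C^1$-small perturbations, as a $C^1$-close normally hyperbolic invariant manifold \cite[Theorem 4.1]{HPS}.

\begin{lemma}\label{restrict}
Let $\mathsf G$ be a pseudo-Riemannian metric and $Z$ a submanifold of critical points of a smooth function $U_0$. Assume that at each point of $Z$ the linearization of $\grad U_0$ has exactly $\dim Z$ eigenvalues on the imaginary axis. Let
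$$F_\delta=\Theta_\delta\,d\big(U_0+\delta U_1(\cdot,\delta)\big),$$
where $U_1$ is smooth and $\Theta_\delta$ is a $C^5$ family of bundle maps with $\Theta_0=\mathsf G^{-1}$. Then $\mathsf G|_Z$ is nondegenerate. If the gradient of $U_1(\cdot,0)|_Z$ with respect to $\mathsf G|_Z$ carries $\cU$, then so does $F_\delta$ for all small $\delta>0$.
\end{lemma}

\begin{proof}
The linearization $\mathsf H$ of $\grad U_0$ is self-adjoint. By assumption its kernel is $TZ$ and is complementary to its range. Hence the range is $TZ^\perp$, and $\mathsf G|_Z$ is nondegenerate.

We apply Fenichel's theorem \cite[Theorem 9.1]{Fen} to the manifold $Z$ of zeros of $F_0$. On any relatively compact open subset of $Z$ it gives a $C^4$ family of embeddings $j_\delta$, with $j_0$ the inclusion, whose images are tangent to $F_\delta$. These images have invariant stable and unstable normal bundles, with rates bounded away from zero. Write $F_\delta\circ j_\delta=dj_\delta(\delta V_\delta)$. Differentiating at $\delta=0$ gives
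$$\mathsf H\,\partial_\delta j_\delta+\grad U_1(\cdot,0)=V_0.$$
So $V_0$ is the gradient of $U_1(\cdot,0)|_Z$. By openness, $V_\delta$ carries $\cU$ for small $\delta$. The rates of $F_\delta$ along the image of $j_\delta$ are $O(\delta)$. Therefore the resulting invariant manifold is also normally hyperbolic in the ambient manifold.
\end{proof}

Let $\R^{a,b}$ denote $\R^{a+b}$ with the flat metric of signature $(a,b)$.

\begin{theorem}\label{cubic}
For all sufficiently large $a$ and $b$ there is a polynomial of degree at most three on $\R^{a,b}$ whose gradient carries $\cU$.
\end{theorem}

\begin{proof}
\emph{Step 1. A gradient field on $T^*N$.} Replacing $V$ by a nearby element of $\cU$, we may assume that it is smooth, has finitely many zeros, and is linear in a chart around each of them. Every real matrix is self-adjoint for some nondegenerate symmetric form. So in these charts $\mathsf G'(V,\cdot)=d\Psi_0$, with $\mathsf G'$ constant and nondegenerate and $\Psi_0$ quadratic. Away from the zeros choose a $1$-form $\vartheta$ with $\vartheta(V)=1$, and for a covector $p$ set
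$$\mathsf b(p)=p\otimes\vartheta+\vartheta\otimes p-p(V)\,\vartheta\otimes\vartheta,\qquad\text{so that}\quad \mathsf b(p)(V,\cdot)=p.$$
After shrinking the charts, extend $\Psi_0$ to $N$ and patch $\mathsf G'$ with $\mathsf b(d\Psi_0)$. This gives a symmetric tensor $\mathsf G'$ on $N$, nondegenerate near the zeros, with $\mathsf G'(V,\cdot)=d\Psi_0$ everywhere. Let $\zeta$ be a cutoff function equal to $1$ near the zeros and supported where $\mathsf G'$ is nondegenerate.

A torsion-free connection on $N$ defines the metric $\mathsf G_0=2\,dp_idx^i-2p_k\Gamma^k_{ij}dx^idx^j$ on $T^*N$, its Riemann extension \cite{PW}. For $K>0$ put
$$\mathsf G=\mathsf G_0+\mathsf G'+K(1-\zeta)\mathsf b(p),\qquad\Psi=\Psi_0+p(V)+\tfrac12K\zeta\,\mathsf G'^{-1}(p,p).$$
Only terms in $dx^idx^j$ have been added to $\mathsf G_0$, so $\mathsf G$ is nondegenerate. The gradient flow of $\Psi$ is
$$\dot x=V+K\zeta\,\mathsf G'^{-1}p,\qquad\dot p=-Kp+\mathsf l(x)p+O(|p|^2),$$
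where $\mathsf l$ does not depend on $K$. The zero section is invariant, the flow on it is that of $V$, and for large $K$ it is normally hyperbolic. Thus $\grad\Psi$ carries $\cU$.

\emph{Step 2. A polynomial on a flat space.} Write $\mathsf G$ as a difference of two Riemannian metrics and apply Nash's embedding theorem to each. This embeds a neighbourhood $Z$ of the zero section isometrically in some $\R^{a,b}$. On a tubular neighbourhood set $U_0(z+v)=\frac12\langle v,v\rangle$ and $U_1(z+v)=\Psi(z)$, for $v\perp T_zZ$. The linearization of $\grad U_0$ is the projection onto the normal space. By Lemma \ref{restrict}, $\grad(U_0+\delta U_1)$ carries $\cU$ for small $\delta$. By approximation in $C^2$, so does the gradient of a polynomial $\sum_{1\leq|I|\leq D}c_Ix^I$, where $I$ denotes a multi-index.

\emph{Step 3. Lowering the degree.} For each $I$ with $2\leq|I|\leq D$ introduce two new variables $s_I,w_I$, and add $ds_I^2+dw_I^2$ to the metric. Write $w_I=x^I$ if $|I|=1$. For $|I|\geq2$ choose a splitting $I=I'+I''$ with $|I''|=1$. For $\kappa>0$ set
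$$U_0=\sum_{|I|\geq2}s_I\,(w_I-\kappa\,w_{I'}w_{I''}),\qquad U_1=\sum_Ic_I\kappa^{1-|I|}w_I.$$
The graph $Z_\kappa=\{s_I=0,\ w_I=\kappa^{|I|-1}x^I\}$ consists of critical points of $U_0$, and on it $U_1=\sum c_Ix^I$. Let $x$ range over a large ball and let $\kappa\to0$. The induced metric of $Z_\kappa$ tends smoothly to that of $\R^{a,b}$, and the normal eigenvalues of the linearization of $\grad U_0$ tend to $\pm1$. So Lemma \ref{restrict} applies for a small fixed $\kappa$, and $U_0+\delta U_1$ is the required polynomial.

To increase $a$ or $b$, apply Lemma \ref{restrict} once more, with $U_0$ the sum of the squares of the new variables.
\end{proof}

\section{Breathers near flat shells.}\label{shells}

On the shells $\rho\leq r\leq1$ considered below, separation of variables reduces the eigenvalue problem for $L$ to real systems of the form
\begin{equation}\label{ode}
h''+\frac{n-1}rh'+\mathsf P(r)h=\lambda h,\qquad w=0,\quad v'=\mathsf E(r)v\quad\text{at }r=\rho\text{ and }r=1.
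\end{equation}
Here $h=(v,w)$, where $w$ is the trace-free part of the tangential components, and $\mathsf P,\mathsf E$ are analytic matrices. The eigenvalues are the zeros, with multiplicity, of the characteristic determinant, which is entire in $\lambda$ and analytic in any parameters. Integration by parts confines them, locally uniformly in the parameters, to a sector opening to the left.

\subsection{Two spectral lemmata.}
We call (\ref{ode}) \emph{resonant} if two of its eigenvalues have sum zero. If it is not resonant, then it has no nonzero imaginary eigenvalue.

\begin{lemma}\label{resonance}
Suppose that (\ref{ode}) depends analytically on a parameter in a connected analytic manifold, and is not resonant for some value of the parameter. Then the resonant values form a closed set of measure zero, which is discrete if the manifold is one dimensional.
\end{lemma}

\begin{proof}
Near any parameter value choose $C>0$ so that all eigenvalues have real part less than $C$ and none has real part $-C$. Let $\lambda_i$ be the finitely many eigenvalues with real part greater than $-C$. The symmetric function $\prod_{i<j}(\lambda_i+\lambda_j)$ is analytic, and it vanishes exactly at the resonant values. The interior of the resonant set is therefore both open and closed, hence empty. So these analytic functions are nontrivial.
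\end{proof}

\begin{lemma}\label{thin}
As $\rho\to1$, exactly $\dim v$ eigenvalues of (\ref{ode}) remain bounded. They converge to the eigenvalues of
$$\mathsf M=\big(\mathsf E'+\mathsf E^2+(n-1)\mathsf E+\mathsf P_{vv}\big)\big|_{r=1}.$$
The real parts of all the others tend uniformly to $-\infty$.
\end{lemma}

\begin{proof}
A solution which satisfies the conditions at $r=1$ is determined by $(v,w')(1)$. The eigenvalues are the zeros of the determinant of
$$(v,w')(1)\longmapsto(\rho-1)^{-1}(v'-\mathsf Ev,\ w)(\rho).$$
By the equation, $(v'-\mathsf Ev)'=(\lambda-\mathsf M)v$ at $r=1$. So this determinant converges locally uniformly to $\det(\lambda-\mathsf M)$, and Hurwitz's theorem gives $\dim v$ convergent eigenvalues.

Now rescale $[\rho,1]$ to unit length. The problem for $(1-\rho)^2\lambda$ extends analytically to $\rho=1$, where it becomes the Neumann problem for $v$ and the Dirichlet problem for $w$ on the unit interval. Hence, for $\rho$ near $1$, only $\dim v$ eigenvalues satisfy $(1-\rho)^2\,\mathrm{Re}\,\lambda>-1$.
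\end{proof}

\subsection{The thin shell.}
Let $n\geq2$ and consider
$$M=[\rho,1]\times S^{n-1}\times S^1,\qquad\bar g=dr^2+r^2g_{S^{n-1}}+dz^2,$$
with the symmetry group generated by $O(n)$ and $z\mapsto-z$. An invariant tensor of frequency $k$ has the form
\begin{equation}\label{mode}
h=(p\,dr^2+a\,r^2g_{S^{n-1}}+b\,dz^2)\cos kz+2c\sin kz\,dr\,dz,
\end{equation}
where $p,a,b,c$ are functions of $r$ and $c$ is absent if $k=0$. Let $D=\partial_r^2+\frac{n-1}r\partial_r-k^2$. The operator $L$ acts on these tensors by
$$L_k(p,a,b,c)=\Big(Dp-\tfrac{2(n-1)}{r^2}(p-a),\ Da+\tfrac2{r^2}(p-a),\ Db,\ Dc-\tfrac{n-1}{r^2}c\Big).$$
Put $n\varphi=(n-1)a+b$. The boundary conditions are $a=b$ and
\begin{gather*}
n\varphi'=2kc+\tfrac{n-1}rp,\\
p'=\tfrac{n-1}r(2\varphi-p),\qquad c'=-\tfrac{n-1}rc-\tfrac k2\big(p+(n-2)\varphi\big).
\end{gather*}
The first line is $\cH'(h)=0$. Given this, the second is $\beta h=0$. So we have a problem of the form (\ref{ode}), with $v=(p,n\varphi,2kc)$ and $w=a-b$. Set
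$$q=\frac{n-2}n,\qquad k_0=\sqrt{n-1},\qquad\tau=\frac{k^2}{k_0^2}.$$
Substitution in Lemma \ref{thin} gives
\begin{equation}\label{matrix}
\frac{\mathsf M}{n-1}=\begin{pmatrix}q-\tau&0&1-q\\ 1-\tau&2q-(1+q)\tau&0\\ (1+q)\tau&-(1+q)\tau&-(1+q)\tau\end{pmatrix}.
\end{equation}
This matrix has trace $3q-(3+2q)\tau$ and determinant $-(1+q)^2\tau(\tau-1)^2$. For $k=0$ only its upper left $2\times2$ block is present.

\begin{lemma}\label{nozero}
If $k>0$ and $k\neq k_0,\ k_0/\rho$, then $\ker L_k=0$. For fixed $\rho$ and large $k$, all eigenvalues of $L_k$ have negative real part.
\end{lemma}

\begin{proof}
Let $h\in\ker L_k$, so that $\Ric'(h)=0$. Set $X=\frac{ra}2\cos kz\,\partial_r+\frac b{2k}\sin kz\,\partial_z$. Then $\tilde h=h-\cL_X\bar g$ has the form (\ref{mode}) with $\tilde a=\tilde b=0$. It is a variation of the base metric of a warped product with warping function $r$. The $rz$ component of $\Ric'(\tilde h)=0$ says that the variation of $\nabla_r\nabla_zr$ vanishes, so $k\tilde p=0$. The spherical component then says that the variation of the base Laplacian of $r$ vanishes, so $k\tilde c=0$. Thus $h=\cL_X\bar g$.

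By (\ref{gauge}), $(k^2-k_0^2/r^2)a=0$ at $r=\rho,1$. So $a=b=0$ there, and $X=0$ on $\partial M$. As $\Delta X=\beta h=0$, we get $X=0$.

For the second claim, regard $k$ as a frequency on a circle of length between $1$ and $2$. On this compact family of manifolds the spectra of $L$ lie in a fixed sector, so the eigenvalues with nonnegative real part are bounded. Elliptic estimates give $\|h\|_{W^{2,2}}\leq C\|h\|_{L^2}$ for their eigentensors, and this bounds $k$.
\end{proof}

\subsection{Hopf bifurcation.}
We use the following theorem of Chow, Mallet-Paret and Yorke \cite{CMY}; see also \cite{Ize}. Let $F(y,\mu)$ be a $C^2$ family of vector fields on $\R^d$, $\mu\in\R$, with $F(0,\mu)=0$. Suppose that $D_yF(0,\mu)$ is invertible for $\mu=0$, has no imaginary eigenvalues for small $\mu\neq0$, and has a different number of eigenvalues with positive real part for $\mu<0$ and for $\mu>0$. Then every neighbourhood of $(0,0)$ contains a nonconstant periodic orbit.

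\begin{proof}[Proof of Theorem \ref{breathers} for $n\geq3$]
Let $i(k)$ be the number of eigenvalues of $L_k$ with positive real part. By Lemmata \ref{resonance} and \ref{nozero}, the $k>0$ for which $L_k$ has an eigenvalue on the imaginary axis form a closed discrete subset of $(0,\infty)$ which is bounded above. Off this set, $i(k)$ is locally constant.

At $\tau_1=3q/(3+2q)$ the matrix (\ref{matrix}) has zero trace and negative determinant. So it has one negative eigenvalue and two with positive real part. At $\tau=1$ its eigenvalues are $0$, $q-1$ and $-2$. By the sign of the determinant, all three are negative at some $\tau_2\in(\tau_1,1)$. Since $q\geq\frac13$, we have $\tau_1\geq\frac3{11}>\frac14$. For $k=0$ the eigenvalues of the $2\times2$ block are $q$ and $2q$. By Lemma \ref{thin} we may fix $\rho$ so close to $1$ that $L_0$ has no eigenvalue on the imaginary axis and
$$i(k_0\sqrt{\tau_1})=2,\qquad i(k_0\sqrt{\tau_2})=0,\qquad2\sqrt{\tau_1}>1/\rho.$$
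Let $k_*$ be the largest point, other than $k_0$ and $k_0/\rho$, at which the one-sided limits of $i$ differ. Then $k_*\geq k_0\sqrt{\tau_1}$. For each integer $j\geq2$ we have $jk_*>k_0/\rho$. So $L_{jk_*}$ is invertible, and the one-sided limits of $i$ at $jk_*$ agree.

Give $S^1$ the length $2\pi/(k_*+\mu)$ and take $\eta=\cH(\bar g)$. The spectrum of the linearized problem is the union of the spectra of $L_{j(k_*+\mu)}$, $j\geq0$. Apply Lemma \ref{centre}. Differentiating (\ref{invariance}) at $y=0$ shows that the eigenvalues of $D_yF(0,\mu)$ are those eigenvalues of the linearized problem which tend to the imaginary axis as $\mu\to0$. So the theorem quoted above applies. It gives a nonconstant periodic solution $g(t)$ of (\ref{rdt}), as close to $\bar g$ in $C^{2,\alpha}$ as we like. The associated Ricci flow is a steady breather.

Suppose that it is a soliton. Then each $g(t)$ satisfies $\Ric+\frac12\cL_Xg=\lambda g$ for a constant $\lambda$ and a field $X$ tangent to $\partial M$. By averaging we may take $X$ invariant. Since $[g^T]$ is constant in time, $\Ric^T$ is a multiple of $g^T$. So $X|_{\partial M}$ is an invariant conformal Killing field of $S^{n-1}\times S^1$. Such a field is a constant multiple of $\partial_z$, and is zero by the reflection symmetry.

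The Bianchi identity gives $\Delta_gX+\Ric(X)=0$. As $\Ric$ is small, the Poincar\'e inequality gives $X=0$. The Ricci flow therefore evolves by scaling, and since $\eta\neq0$ it is static. Hence $\partial_tg=\cL_Wg$. The tension field of $\mathrm{id}:(M,g)\to(M,\bar g)$ is $-W$, and $W=0$ on $\partial M$, so
$$\frac d{dt}\int_M\tr_g\bar g\,dV_g=-2\int_M|W|^2_{\bar g}\,dV_g.$$
By periodicity $W=0$. Then $g(t)$ is constant, a contradiction.
\end{proof}

\section{Universality on 3-manifolds.}\label{three}

Let $T^2$ be a flat torus with coordinates $x=(\theta,z)$, and let $\Lambda\subset\R^2$ be the lattice of frequencies $\xi=(m,k)$ for which $e^{i\xi\cdot x}$ is defined on $T^2$. We take
$$M=[\rho,1]\times T^2,\qquad\bar g=dr^2+r^2d\theta^2+dz^2,$$
with the symmetry $x\mapsto-x$. The metric $\bar g$ is flat for every $\Lambda$; the coordinate $\theta$ need not have period $2\pi$. The outer boundary $\Sigma=\{r=1\}$ has $\cA=d\theta^2$ and $\cH=1$. The inner boundary has $\cH=-1/\rho$.

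On tensors of frequency $\pm\xi$, the operator $L$ is a problem $L_{\rho,\xi}$ of the form (\ref{ode}). For $\xi\neq0$, in the orthonormal frame $(\partial_r,r^{-1}\partial_\theta,\partial_z)$, the components $h_{12},h_{13}$ are multiples of $\sin\xi\cdot x$ and the others are multiples of $\cos\xi\cdot x$. This problem is defined and analytic for all $\rho\in(0,1)$ and $\xi\in\R^2\setminus\{0\}$.

\subsection{A large indefinite kernel.}
For $|\xi|=1$ let $X_\xi$ be the harmonic vector field which vanishes at $r=\rho$ and satisfies
\begin{equation}\label{Xxi}
X_\xi=\cos(\xi\cdot x)\,\partial_r+\sin(\xi\cdot x)\,(-m\partial_\theta+k\partial_z)\qquad\text{on }\Sigma.
\end{equation}

\begin{lemma}\label{kernel}
The kernel of $L_{\rho,0}$ is spanned by a tensor $h_0$ with $\varphi_{h_0}=1$ and $G(h_0,h_0)<0$. Let $\xi\neq0$ and $m^2+\rho^2k^2\neq1$. Then $\ker L_{\rho,\xi}=0$ unless $|\xi|=1$. If $|\xi|=1$, it is spanned by $h_\xi=\cL_{X_\xi}\bar g$, and
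\begin{equation}\label{Gxi}
\varphi_{h_\xi}|_\Sigma=2k^2\cos\xi\cdot x,\qquad G(h_\xi,h_\xi)=2\int_M|\nabla X_\xi|^2-3k^2|\Sigma|.
\end{equation}
\end{lemma}

\begin{proof}
In dimension three, $\Ric'(h)=0$ implies that the linearized curvature vanishes. So every $h\in\ker L$ equals $\cL_X\bar g$ on the universal cover.

Let $\xi\neq0$ and work with complex tensors of frequency $\xi$. The translations in $x$ act on the finite dimensional span of $X$ and the Killing fields. Their generalized weights on the Killing fields are $0$ and $\pm(1,0)$, and $\xi$ is none of these. So $X$ may be chosen of frequency $\xi$.

By (\ref{gauge}), the normal part $u$ of $X$ satisfies $(m^2/r^2+k^2-1/r^2)u=0$ at $r=\rho,1$. The condition $h\in\cX$ determines the tangential part $Y$ from $u$, because the conformal Killing operator of a flat $2$-torus is invertible on each nonzero frequency. Hence $X=0$ at $r=\rho$, and also at $r=1$ unless $|\xi|=1$. If $|\xi|=1$, the field (\ref{Xxi}) satisfies $\cL_Y\bar g^T+2u\,d\theta^2=2k^2u\,\bar g^T$. As $X$ is harmonic, this identifies the kernel. In (\ref{Ggauge}) the boundary integrand has mean $\frac12(2(k^2-m^2)+m^2+1)=\frac32k^2$ on $\Sigma$, which gives (\ref{Gxi}).

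Now let $\xi=0$. After subtracting some $\cL_{f(r)\partial_r}\bar g$ we have $h(\partial_r,\cdot)=0$. The linearized Riccati equation then determines $h$ from $h$ and $\partial_rh$ at $r=1$, and these are subject to the linearized Gauss equation. This leaves five dimensions. They are filled by the tensors $\cL_X\bar g$ with $X$ the sum of a constant multiple of $\partial_r$ and a linear vector field $Y$ on $\R^2$.

So an element of the kernel has $X=f(r)\partial_r+Y$. By (\ref{gauge}), $f(\rho)=f(1)=0$, and $Y$ is conformal for both $d\theta^2+dz^2$ and $\rho^2d\theta^2+dz^2$. Thus $Y$ is a dilation, and $\beta h=0$ determines $f$. The kernel is spanned by
$$h_0=\mathsf T+\cL_{f\partial_r}\bar g,\qquad\mathsf T=r^2d\theta^2+dz^2,$$
where $f\not\equiv0$ because $\beta\mathsf T=-dr/r$. Since $\beta h_0=0$, integration by parts gives $G(h_0,\cL_{f\partial_r}\bar g)=0$. Therefore $0=G(\mathsf T,\mathsf T)=G(h_0,h_0)+2\int|\nabla(f\partial_r)|^2$.
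\end{proof}

Let $\pm\xi_1,\dots,\pm\xi_d$ be all the unit vectors of $\Lambda$. Write $\xi_j=(m_j,k_j)$ and $h_j=h_{\xi_j}$.

\begin{lemma}\label{choice}
For every $d_0$ there are $\rho\in(0,1)$ and a square lattice $\Lambda$ such that
\begin{enumerate}
\item The only eigenvalue of $L$ on the imaginary axis is $0$, and it is semisimple. The tensors $h_0,\dots,h_d$ form a $G$-orthogonal basis of $E=\ker L$, with $G(h_j,h_j)\neq0$, and all $k_j\neq0$.
\item At least $d_0$ of the numbers $G(h_j,h_j)$, $j\geq1$, are positive and at least $d_0$ are negative.
\item If $\sum n_j\xi_j=0$ with $n_j\in\Z$ and $\sum|n_j|\leq6$, then all $n_j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{Gxi}), $G(h_\xi,h_\xi)/|\Sigma|$ is an analytic function of $\rho$ and of the unit vector $\xi$, independent of $\Lambda$. It is positive at $\xi=(1,0)$. At $\xi=(0,1)$, compare the harmonic field $X_\xi$ with
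$$X=\frac{\log(r/\rho)}{\log(1/\rho)}\,\big(r\cos z\,\partial_r+\sin z\,\partial_z\big).$$
As $\rho\to0$ we have $\frac2{|\Sigma|}\int|\nabla X|^2\to\int_0^1(3+r^2)r\,dr=\frac74<3$. So there are an open interval of small $\rho$ and two short arcs of the unit circle on which this function has opposite signs.

Let $\varpi=3+2i$ and $\Lambda=e^{i\phi}13^{-J/2}\Z[i]$. By unique factorization in $\Z[i]$, the unit vectors of $\Lambda$ are
$$e^{i\phi}13^{-J/2}\,i^l\varpi^p\bar\varpi^{J-p},\qquad0\leq l\leq3,\quad0\leq p\leq J.$$
Since $\varpi/\bar\varpi$ is not a root of unity, we can fix $J$ so large that each arc contains $d_0$ of them, for every $\phi$. This gives (2).

A relation as in (3) reads $\sum c_p\varpi^p\bar\varpi^{J-p}=0$, with $c_p\in\Z[i]$ and $\sum|c_p|\leq6$. If it is nontrivial, it has at least two nonzero coefficients. The first is divisible by $\varpi$ and the last by $\bar\varpi$. Then $\sum|c_p|\geq2\sqrt{13}>6$, which proves (3).

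We show that (1) holds for almost every $(\rho,\phi)$. For almost every pair, $\Lambda$ misses the ellipse $m^2+\rho^2k^2=1$, which contains $\pm(1,0)$, and $G(h_j,h_j)\neq0$ for all $j$. In view of Lemmata \ref{green} and \ref{kernel}, it remains to prove that for almost every pair no $L_{\rho,\xi}$ with $\xi\in\Lambda$ is resonant.

The squared length $\tau$ of a nonzero lattice vector is rational. By Lemma \ref{resonance}, applied on $(0,1)\times\{|\xi|^2=\tau\}$, it is enough to show that $L_{\rho,(0,\sqrt\tau)}$ is not resonant for $\rho$ near $1$. At this frequency $L_{\rho,\xi}$ is the direct sum of the operator $L_k$ of Section \ref{shells}, with $n=2$, a Dirichlet problem for $h_{23}$, and the problem
$$Dh_{12}-4r^{-2}h_{12}=\lambda h_{12},\qquad h_{12}'=-2r^{-1}h_{12}\quad\text{at }r=\rho,1.$$
By Lemma \ref{thin} and (\ref{matrix}), the bounded eigenvalues converge to $-\tau$ and to the roots of
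$$\lambda^3+3\tau\lambda^2+(3\tau^2-\tau)\lambda+\tau(\tau-1)^2.$$
Two of these roots have sum zero only if $3\tau(3\tau^2-\tau)=\tau(\tau-1)^2$. This means $8\tau^2-\tau-1=0$, which has no rational solution. The value of the cubic at $\lambda=\tau$ is $\tau(8\tau^2-3\tau+1)>0$. So there is no resonance.

For $\xi=0$ only two eigenvalues remain bounded as $\rho\to1$. By Lemmata \ref{green} and \ref{kernel}, exactly one of them is zero. So $L_{\rho,0}$ is not resonant for $\rho$ near $1$, and Lemma \ref{resonance} applies again.
\end{proof}

\subsection{The reduced action.}
Fix $\rho$ and $\Lambda$ as in Lemma \ref{choice}. Let $\mathcal P$ be the space of even trigonometric polynomials on $\Sigma$ with frequencies $|\xi|\leq3$. Functions on $\Sigma$ are extended by zero to the inner boundary. Our boundary data will be
$$\gamma=\bar g^T,\qquad\eta=\cH(\bar g)+\mu,\qquad\mu\in\mathcal P.$$
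Let $\chi_0=1$ and $\chi_j=\cos\xi_j\cdot x$, and write $\langle\!\langle\cdot\rangle\!\rangle$ for the mean over $(\Sigma,\bar g^T)$. For $h\in\cX$ set
$$y_j(h)=\langle\!\langle\chi_j\varphi_h\rangle\!\rangle,\qquad y=(y_0,y')\in\R\times\R^d.$$
By Lemma \ref{kernel} these are linear coordinates on $E$, in which $G$ is diagonal.

The linear map $(h,f)\mapsto\big(Lh,\ Bh-(0,\sum f_j\chi_j),\ y(h)\big)$ on $\cX\times\R^{d+1}$ has index zero. It is injective: if $(h,f)$ is in its kernel, then $\beta h=0$, and (\ref{greenf}) with $\tilde h\in E$ gives $f=0$, so $h\in E$ and $h=0$. By the implicit function theorem there is a unique small $(h_\flat,f)$, depending smoothly on small $(y,\mu)$, with
\begin{equation}\label{LS}
Q(h_\flat)=0,\qquad\cB(h_\flat,\mu)=\Big(0,\sum_{j=0}^df_j\chi_j\Big),\qquad y(h_\flat)=y.
\end{equation}
For $g=\bar g+h_\flat$ the Bianchi identity gives $\Delta_gW+\Ric(W)=0$. Hence $W=0$ and $g$ is flat. By uniqueness,
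\begin{equation}\label{shift}
f\Big(y,\mu+\sum s_j\chi_j\Big)=f(y,\mu)-s.
\end{equation}

\begin{lemma}\label{action}
There is a smooth function $U(y,\mu)$ with $f=d_yU$, such that
\begin{enumerate}
\item $U(y,0)=-y_0\,\sigma(y')+O(|y|^4)$, where $\sigma(y')=\sum_{j\geq1}y_j^2/(2k_j^2)$.
\item For every homogeneous polynomial $P(y')$ of degree $l\in\{2,3\}$ there is a $\mu_P\in\mathcal P$ with
$$D_\mu U(y,0)\,\mu_P=P(y')+O(|y|^{l+1}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g^T=e^{2\omega}\bar g^T$ on $\Sigma$. Along the family of flat metrics (\ref{LS}), formula (\ref{firstvar}) gives
$$dS=-|\Sigma|\,\big\langle\!\big\langle e^{2\omega}\big(d\mu+\textstyle\sum\chi_j\,df_j\big)\big\rangle\!\big\rangle.$$
So the form $\sum f_j\,dy_j-\langle\!\langle(e^{2\omega}-1)\,d\mu\rangle\!\rangle$ is closed. Let $U$ be its primitive with $U(0,0)=0$.

From now on $\mu=0$. The equations (\ref{LS}) have translation invariant coefficients, and their linearization preserves frequencies. By induction on $|I|$ we obtain the following rule.
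\begin{itemize}
\item[$(*)$] The Taylor coefficient of $y^I$ in $h_\flat$ and in $\sum f_j\chi_j$ contains only frequencies which are sums of $I_j$ terms $\pm\xi_j$, for each $j\geq1$.
\end{itemize}
Let $\cA^\circ$ be the trace-free part of $\cA$, and $\cH=1+\sum f_j\chi_j$. With all operators and norms taken with respect to $\bar g^T$, the Codazzi and Gauss equations of $\Sigma$ are
\begin{equation}\label{GC}
\dive\cA^\circ=\tfrac12e^{2\omega}d\cH,\qquad\Delta\omega=\tfrac12e^{-2\omega}|\cA^\circ|^2-\tfrac14e^{2\omega}\cH^2.
\end{equation}
The divergence is injective on trace-free tensors of each nonzero frequency.

To prove (1), first let $y'=0$. Solving (\ref{LS}) among translation invariant tensors shows that $g$ is translation invariant and $f_j=0$ for $j\geq1$. Then $g$ is a cylindrical shell with radii $\rho$ and $(1+f_0)^{-1}$. The eigenvalues of one boundary metric relative to the other have ratio $\rho^2(1+f_0)^2$. This ratio and the eigendirections depend only on the two conformal classes. Hence $f_0=0$, and $\cA=s\,d\theta^2$ on $\Sigma$, where $s=e^{2\omega}=1+y_0$.

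Differentiate in $y_j$, $j\geq1$, at this point. By translation invariance only the frequency $\xi_j$ appears. So $\dot\omega=s^{-1}\chi_j$ and $\dot\cH=\dot f_j\chi_j$. The Codazzi equation gives $\dot\cA^\circ=\frac12s\dot f_j\chi_j\,(2\xi_j\otimes\xi_j-\bar g^T)$, and the Gauss equation gives
$$-s^{-1}=\tfrac12s\dot f_j\,(m_j^2-k_j^2-1)-1.$$
Thus
$$\frac{\partial f_i}{\partial y_j}(y_0,0)=-\frac{y_0\,\delta_{ij}}{(1+y_0)^2k_j^2},\qquad i,j\geq1.$$
By $(*)$ and Lemma \ref{choice}(3), the $f_j$ with $j\geq1$ contain no monomials $y_ay_b$ with $a,b\geq1$. Together these facts give (1).

For (2), let $I$ be a multi-index in $y'$ with $|I|=l$, and $\Xi=\sum I_j\xi_j$. By Lemma \ref{choice}(3) we have $\Xi\neq0$ and $|\Xi|\neq1$. By the same property and $(*)$,
$$\langle\!\langle e^{2\omega}\cos\Xi\cdot x\rangle\!\rangle=C_I\,y^I+O(|y|^{l+1}).$$
The left-hand side is $-D_\mu U(y,0)\cos\Xi\cdot x$. So it suffices to show that $C_I\neq0$.

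Put $y_0=0$, and let $\omega_i$ be the part of $\omega$ of degree $i$ in $y'$. Then $\omega_1=\sum_{j\geq1}y_j\chi_j$. By (1), $\cH$ has no terms of degree one, its terms of degree two are constant on $\Sigma$, and its terms of degree three have only the frequencies $0,\pm\xi_j$. By the Codazzi equation and $(*)$, the same holds for $\cA^\circ$. When $\cH$ and $\cA^\circ$ take their unperturbed values, the Gauss equation is
$$\Delta\omega=-\tfrac12\sinh2\omega=-\omega-\tfrac23\omega^3-\cdots.$$
It follows that $(\Delta+1)\omega_2$ is constant. As $\omega_2$ has no frequency of length one, $\omega_2$ is constant. Then, modulo the frequencies $0,\pm\xi_j$, we have $(\Delta+1)\omega_3=-\frac23\omega_1^3$.

Write $[\,\cdot\,]_\Xi$ for the component of frequency $\pm\Xi$. The part of $[e^{2\omega}]_\Xi$ of degree $l$ is
$$2[\omega_1^2]_\Xi\quad\text{if }l=2,\qquad\big[2\omega_3+\tfrac43\omega_1^3\big]_\Xi=\frac43\,\frac{|\Xi|^2}{|\Xi|^2-1}\,[\omega_1^3]_\Xi\quad\text{if }l=3.$$
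In both cases it is a nonzero multiple of $y^I\cos\Xi\cdot x$.
\end{proof}

\subsection{The reduced flow.}
Apply Lemma \ref{centre} with $r=6$, and reparametrize the centre manifold so that $y(h_c(y,\mu))=y$. Let $\mathsf G=G|_E/(2|\Sigma|)$, viewed as a flat metric on $\R^{d+1}$. The next lemma is the usual comparison between the centre manifold and the Lyapunov--Schmidt reductions; compare \cite{CH}.

\begin{lemma}\label{compare}
We have $F(y,\mu)=\Theta(y,\mu)\,d_yU(y,\mu)$, where $\Theta$ is a $C^5$ matrix function with $\Theta(0,0)=\mathsf G^{-1}$.
\end{lemma}

\begin{proof}
Let $w=h_c-h_\flat$, so that $y(w)=0$. Let $\tilde L$ and $\tilde B$ be the averages of the derivatives of $Q$ and $\cB$ over the segment from $h_\flat$ to $h_c$. Subtracting (\ref{LS}) from (\ref{invariance}) gives
$$\tilde Lw-D_yh_c\cdot F=0,\qquad\tilde Bw=-\Big(0,\sum f_j\chi_j\Big).$$
The left-hand sides define a linear operator on pairs $(w,F)\in\ker y\times\R^{d+1}$, which is $C^5$ in $(y,\mu)$. At the origin it has index zero, and it is injective because the eigenvalue $0$ is semisimple. So it is invertible nearby, and $F=\Theta f$.

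To compute $\Theta(0,0)$, solve the system at the origin for an arbitrary $f$. Then $Lw=F\in E$, so $\beta w=0$. Formula (\ref{greenf}) gives $G(F,\tilde h)=2|\Sigma|\sum f_jy_j(\tilde h)$ for all $\tilde h\in E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $d_0$ so that Theorem \ref{cubic} holds for all $a,b\geq d_0-1$, and take $\rho,\Lambda$ from Lemma \ref{choice}. Let $P_l(y')$ be homogeneous polynomials of degrees $l=1,2,3$, with $P_1=\sum_{j\geq1}p_jy_j$. For small $\delta>0$ define
$$\hat\mu=\delta\mu_{P_3}+\delta^2\mu_{P_2},\qquad\mu(\delta)=\hat\mu+\sum_{j\geq0}f_j(0,\hat\mu)\chi_j-\delta^2\chi_0-\delta^3\sum_{j\geq1}p_j\chi_j.$$
By (\ref{shift}),
$$f(y,\mu(\delta))=f(y,\hat\mu)-f(0,\hat\mu)+d_y(\delta^2y_0+\delta^3P_1).$$
Put $y=\delta z$, $z=(z_0,z')$. Lemma \ref{action} and Taylor's formula give, up to an additive constant,
$$U(\delta z,\mu(\delta))=\delta^3\big(U_0(z)+\delta U_1(z,\delta)\big),\qquad U_0=z_0\,(1-\sigma(z')),$$
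where $U_1$ is smooth and
$$U_1(z,0)=U^{(4)}(z)+R(z)+(P_1+P_2+P_3)(z').$$
Here $U^{(4)}$ is the quartic part of $U(\cdot,0)$. The quadratic form $R$ comes from the terms of second order in $\hat\mu$, and depends only on $P_3$. Choosing $P_3$ first and then $P_2$ and $P_1$, we can arrange that, up to a constant,
\begin{equation}\label{free}
U_1((0,z'),0)=U^{(4)}(0,z')+P(z')
\end{equation}
for any prescribed polynomial $P$ of degree at most three. By Lemma \ref{compare}, the flow on the centre manifold is
$$\dot z=\delta\,\Theta(\delta z,\mu(\delta))\,d\big(U_0+\delta U_1(\cdot,\delta)\big).$$

We check the hypotheses of Lemma \ref{restrict}. The ellipsoid $\{z_0=0,\ \sigma(z')=1\}$ has codimension two and consists of critical points of $U_0$. The two normal eigenvalues of the linearization of $\grad U_0$ satisfy
$$\lambda^2=\mathsf G^{-1}(dz_0,dz_0)\,\mathsf G^{-1}(d\sigma,d\sigma).$$
The first factor is negative by Lemma \ref{kernel}. Pick $j\geq1$ with $G(h_j,h_j)<0$, and let $z_*$ be a point of the ellipsoid on the $z_j$-axis. The second factor is negative on a neighbourhood $Z$ of $z_*$ in the ellipsoid. So the two eigenvalues are real and nonzero on $Z$. The metric $\mathsf G|_Z$ has signature $(a,b)$ with $a,b\geq d_0-1$.

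Suitable multiples $u=(u_i)$ of the remaining variables $z_i$, $i\neq0,j$, are coordinates on $Z$ centred at $z_*$, in which $\mathsf G|_Z$ equals the metric of $\R^{a,b}$ at $u=0$. Let $P_*$ be the polynomial of Theorem \ref{cubic} and $P_\kappa(z')=P_*(u/\kappa)$. In the coordinates $u/\kappa$, the field $\kappa^2\grad_ZP_\kappa$ converges to $\grad P_*$ in $C^1_{loc}$ as $\kappa\to0$. Fix $\kappa$ so that it carries $\cU$. Then fix $K$ so large that $\grad_Z(U^{(4)}+KP_\kappa)$ carries $\cU$, and take $P=KP_\kappa$ in (\ref{free}).

By Lemma \ref{restrict}, $F(\cdot,\mu(\delta))$ carries $\cU$ for small $\delta>0$. The invariant manifold lies in a ball of radius $O(\delta)$, hence in the domain of $h_c$. By openness we may replace $\mu(\delta)$ by a nearby $\mu\in\mathcal P$ in which the coefficients of the functions $\cos\xi\cdot x$, $0<|\xi|\leq3$, are nonzero and have distinct absolute values. Let $\iota$ be the corresponding embedding of $N$, and define
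$$g_x=\bar g+h_c(\iota(x),\mu),\qquad x\in N.$$
Statement (2) of the theorem now follows from (\ref{invariance}) and the definition of $\cU$.

For (1), suppose $g_x$ and $g_{x'}$ are isometric. The isometry preserves $\Sigma$, which is the component where $\eta>0$. On $\Sigma$ it is a conformal automorphism of the flat torus, hence a Euclidean motion, and it preserves $\mu$. By the choice of $\mu$, its linear part sends every $\xi\in\Lambda$ with $|\xi|\leq3$ to $\pm\xi$, so this linear part is $\pm\mathrm{id}$. These frequencies generate $\Lambda$, so its translation part is trivial. Since both metrics are even, they induce the same metric on $\Sigma$. This metric determines $y$. Hence $\iota(x)=\iota(x')$ and $x=x'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chaos} and end of the proof of Theorem \ref{breathers}]
For the corollary, let $V$ generate the geodesic flow of a closed hyperbolic surface. It has positive topological entropy, infinitely many periodic orbits and a dense orbit. By Anosov's structural stability theorem, $V'$ is orbit equivalent to $V$ if $\varepsilon$ is small. So it has the same three properties.

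For $n=2$ in Theorem \ref{breathers}, take a nowhere vanishing $V$ on $N=S^1$. We obtain a steady breather whose time slices are not all isometric. It is not a soliton, because $\max\cH=\max\eta>0$ is constant in time and this rules out scaling.

In any dimension, an isometry invariant functional is periodic along a steady breather. If it is monotone, it is constant along the breather. This is the last assertion of Theorem \ref{breathers}.
\end{proof}

\section{A collapsing singularity.}\label{collapsing}

In \cite{G1}, flat metrics with thin collars are used to show that the existence time is not controlled by the curvature. In the following example the collar itself disappears in finite time, faster than the curvature scale.

\begin{proof}[Proof of Theorem \ref{collapse}]
Let $T^n$ be a square torus. The metrics on $[0,1]\times T^n$ which are invariant under its isometries have the form
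$$g=ds^2+a(s)^2g_{T^n},\qquad0\leq s\leq\ell.$$
Put $u=a_s/a$. The eigenvalues of the curvature operator are $-(u_s+u^2)$ and $-u^2$. The condition $\cH=-n$ means $u(0)=1$ and $u(\ell)=-1$.

Start from such a metric with $|u|\leq1$ and $\ell=\frac15$. By \cite[Theorem 1.1]{G1}, the Ricci--DeTurck problem has a unique short-time solution, which is $C^{1,\alpha}$ up to $t=0$ and smooth for $t>0$. By uniqueness it is invariant. Restarting at a small positive time, we obtain a smooth invariant Ricci flow satisfying (\ref{data}), with $|u|\leq2$ and $\ell\leq\frac14$ initially. Extend it to a maximal interval $[0,T)$. Smooth solutions are unique \cite[Theorem 1.3]{G1}, so it stays invariant.

The Ricci flow equations are $\partial_t\log a=u_s+nu^2$ and $\partial_t\,ds=n(u_s+u^2)\,ds$. They give
$$u_t=u_{ss}+nuu_s-nu^3,\qquad\ell'=-2n+n\int_0^\ell u^2\,ds.$$
By the maximum principle $|u|\leq2$. Hence $-2n\leq\ell'\leq-n$, and $T<\infty$.

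The arclength coordinate of a fixed point of $M$ changes at the bounded rate $n(u-1)+n\int_0^su^2$. So in the variables $\varsigma=s/\ell\in[0,1]$ and $\tau=\int_0^t\ell^{-2}dt$ we have
$$u_\tau=u_{\varsigma\varsigma}+\ell b\,u_\varsigma-n\ell^2u^3,$$
with $b$ bounded and with constant boundary values. The $W^{2,1}_p$ estimates on unit $\tau$-intervals give $|u_\varsigma|\leq C$. On the other hand, $\max|u_\varsigma|\geq2$ by the boundary conditions. Since $\ell\leq\frac14$ and $|u|\leq2$, it follows that
$$C^{-1}\ell^{-1}\leq\max|\Rm|\leq C\ell^{-1}.$$
We have $\cA=-g^T$, and by \cite[Theorem 1.4]{G1} the flow continues as long as $|\Rm|$ and $|\cA|$ are bounded. Therefore $\ell\to0$ as $t\to T$, and
$$n(T-t)\leq\ell(t)\leq2n(T-t).$$
This proves the curvature bounds.

Finally, $a$ varies by a bounded factor on $[0,\ell]$. So $B(x,r)$ lies in the product of $[0,\ell]$ with a ball of radius $Cr$ in the torus through $x$, and its volume is at most $C\ell r^n$.
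\end{proof}

After rescaling by the curvature, the boundary injectivity radius of this flow tends to zero. So the collar hypothesis of the compactness theorem in \cite{G2} is not automatic at a singularity, even for constant boundary data.

\end{document}
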